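\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\theoremstyle{remark}
\newtheorem{qst}[lma]{Question}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\Prim}{Prim}

\title{Pure C*-algebras and the Jiang--Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Jiang--Su algebra embeds unitally into every unital, pure $C^*$-algebra, uniquely up to approximate unitary equivalence. This answers a question of Perera, Thiel and Vilalta.

More generally, a $C^*$-algebra $A$ is pure if and only if $C'\cap A_\U$ is pure for every separable subalgebra $C\subseteq A_\U$ of locally finite nuclear dimension. We assume nothing about ideals, exactness, stable rank or linearity of quasitraces.
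\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra is \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible \cite{Win12}. Absorption of the Jiang--Su algebra $\Z$ implies pureness \cite{Ror04}. For separable, nuclear algebras, the passage from comparison and divisibility back to $\Z$-stability was recently achieved in \cite{OA2}, after earlier work including \cite{Win12,RT17}. Outside the nuclear class the two properties differ: reduced free group $C^*$-algebras are pure \cite{AGKP} but not $\Z$-stable.

Perera, Thiel and Vilalta \cite{PTV} proved that a separable $C^*$-algebra is $\Z$-stable precisely when its central sequence algebra is pure. They proposed viewing pureness as a noncentral form of $\Z$-stability, and asked whether every unital, pure $C^*$-algebra contains $\Z$ unitally \cite[Question~3.4]{PTV}. This was known in stable rank one \cite[Proposition~7.6.5]{APT18}. In general, Ng and Robert \cite{NR16} had obtained maps from the individual dimension-drop algebras.

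Uniqueness of such embeddings also requires regularity. It holds for simple, nonelementary algebras of stable rank one with strict comparison and a unique quasitrace \cite{Rob12}. Pagliero \cite{Pag26} proved it, in asymptotic form, for selfless algebras, and showed that it fails for the full free product $\Z*_{\mathbb C}\Z$. We settle existence and uniqueness for all unital, pure algebras.

\begin{thmIntro}[see \ref{exist} and \ref{unique}]
Let $A$ be a unital, pure $C^*$-algebra. Then there is a unital $*$-homomorphism $\Z\to A$, and any two are approximately unitarily equivalent.
\end{thmIntro}

This rests on a characterization of pureness by relative commutants.

\begin{thmIntro}[see \ref{char}]\label{introB}
For a $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}[{\rm(1)}]
\item $A$ is pure.
\item $C'\cap A_\U$ is pure for every separable $C\subseteq A_\U$ of locally finite nuclear dimension.
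\item $(C'\cap A_\U)/(C^\perp\cap A_\U)$ is pure for every such $C$.
\end{enumerate}
\end{thmIntro}

With $C$ ranging over \emph{all} separable subalgebras, (2) and (3) characterize separable $\Z$-stability \cite[Theorem~3.8]{PTV}. The two regularity properties thus differ only in the subalgebras on which they are tested. Our class of test algebras contains the approximately subhomogeneous algebras and, by \cite{OA3}, all separable, nuclear, $\Z$-stable algebras. Maps from these into a pure algebra factor as they would if the codomain absorbed $\Z$.

\begin{thmIntro}[see \ref{factor}]
Let $A$ be unital and pure, and let $C$ be separable with locally finite nuclear dimension. Up to approximate unitary equivalence, every $*$-homomorphism $C\to A$ extends to $C\otimes\Z$.
\end{thmIntro}

The absorption proof in \cite{OA2} uses averaging against traces. Quasitraces on a general $C^*$-algebra need not be linear \cite{OA4}, so we work with Cuntz classes throughout. In Section~\ref{sec2} we move hereditary subalgebras into almost orthogonal position. Section~\ref{sec3} proves Theorem~\ref{introB}, and Section~\ref{sec4} treats embeddings of $\Z$. We do not know whether Theorem~\ref{introB} holds for all nuclear $C$ (Question~\ref{question}).

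\section{Orthogonal position in pure $C^*$-algebras}\label{sec2}

In this section, we show that two hereditary subalgebras of a pure algebra can be shrunk until they are almost orthogonal, without vanishing in prescribed representations; see Proposition~\ref{orth}.

In a Cuntz semigroup, $x<_s y$ means that $(k+1)x\le ky$ for some $k$. \emph{Almost unperforation} says that this implies $x\le y$. An algebra is \emph{$n$-almost divisible} if for $x'\ll x$ and $k\ge1$ there is $z$ with $kz\le x$ and $x'\le(n+1)(k+1)z$; \emph{almost divisibility} is the case $n=0$. Pureness passes to matrix algebras, hereditary subalgebras and quotients \cite{APTV,PTVext}.

We write $\her(a)=\overline{aBa}$, and $B^\dagger$ for the forced unitization of $B$. Order zero maps are completely positive and contractive, and we use their structure theory \cite{WZ09} freely. A positive contraction $b$ is a \emph{unit for} $a$ if $ba=a=ab$. We write $a\lhd b$ if $x^*x=a$ and $bx=x$ for some contraction $x$, possibly a rectangular matrix. By R{\o}rdam's lemma, if $a\precsim b$ are positive contractions and $b^+$ is a unit for $b$, then $(a-\ep)_+\lhd b^+$ for all $\ep>0$. The function $\gamma_\delta$ is $0$ on $[0,\delta/2]$, is $1$ on $[\delta,\infty)$, and is linear in between.

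\begin{lma}\label{relations}
A $C^*$-algebra $A$ is pure if and only if the following hold for all $n,k\ge1$, all positive contractions $a,b\in M_n(A)$, and all $\ep,\delta>0$:
\begin{enumerate}[{\rm(1)}]
\item If $(k+1)[(a-\ep)_+]\le k[(b-\delta)_+]$, then $(a-2\ep)_+\lhd\gamma_\delta(b)$.
\item There is an order zero map $\theta\colon M_k\to M_n(A)$ with $\gamma_\ep(a)\theta=\theta$ and $(a-2\ep)_+\lhd\theta(e_{11})\otimes1_{k+1}$.
\end{enumerate}
Consequently, if $A$ is pure, then so are $\ell^\infty(A)$, $A_\infty=\ell^\infty(A)/c_0(A)$, and the ultrapower $A_\U$ along any free ultrafilter $\U$ on $\mathbb N$.
\end{lma}

\begin{proof}
Almost unperforation gives (1). Almost divisibility gives $z$ with $kz\le[(a-\ep)_+]$ and $[(a-\frac54\ep)_+]\le(k+1)z$. By \cite[Lemma~2.4]{RR13}, there is an order zero map $\theta_0\colon M_k\to\her((a-\ep)_+)$ with $[(a-\frac32\ep)_+]\le(k+1)[(\theta_0(e_{11})-\eta)_+]$ for some $\eta>0$. Then $\theta=\gamma_\eta(\theta_0)$ satisfies (2).

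The converse holds because every Cuntz class is the supremum of classes of cut-downs in matrix algebras. The witnesses in (1) and (2) are contractive, so both conditions pass coordinatewise to $\ell^\infty(A)$.
\end{proof}

For the rest of this section, $B$ is pure. We identify irreducible representations $\pi$ with their kernels. An element $z$ is \emph{visible} on $K\subseteq\Prim(B)$ if $\pi(z)\ne0$ for all $\pi\in K$. The function $\pi\mapsto\|\pi(z)\|$ is lower semicontinuous, and $\{\pi:\|\pi(z)\|\ge t\}$ is compact for $t>0$. In particular, an element visible on a compact set has norm bounded below there, and functional calculus can make that norm equal to one.

\begin{lma}\label{small}
Let $a,b\in B_+$ be visible on a compact set $K$.
\begin{enumerate}[{\rm(1)}]
\item For each $k$, there is an order zero map $\theta\colon M_k\to\her(a)$ whose range has a unit in $\her(a)$ and such that $\theta(e_{11})$ has norm one on $K$.
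\item Some contraction in $\overline{bBa}$ has norm one on $K$.
\end{enumerate}
\end{lma}

\begin{proof}
Part (1) follows from Lemma~\ref{relations}(2) with small $\ep$. For (2), compactness gives $z_1,\dots,z_L$ such that $a_0=\sum az_jb^2z_j^*a$ is visible on $K$. Apply (1) to $a_0$ with $k=L+1$. Then $(L+1)[\theta(e_{11})]\le[a_0]\le L[b]$, so $\theta(e_{11})\precsim b$. Choose $x$ with $x^*x=(2\theta(e_{11})-1)_+$ and $xx^*\in\her(b)$.
\end{proof}

The next three results follow the method introduced in \cite{OA1} for purely infinite algebras: a graph construction, a scaling element, and an iteration made uniform by passing to a product. A related shrinking result is used in \cite{OA2}. We prove the version that we need.

\begin{lma}\label{avoid}
Let $g,h\in B_+$ be visible on a compact set $K$, and let $T_1,T_2\in B$. There are contractions $S_1,S_2\in\overline{hBg}$ such that no $\pi\in K$ annihilates both $(T_1-S_1)g$ and $(T_2-S_2)g$.
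\end{lma}

\begin{proof}
Choose orthogonal $e_1,e_2\in\her(h)_+$, visible on $K$, with a common unit $h_0\in\her(h)$. We may replace $g$ by any positive element of $\her(g)$ visible on $K$. By Lemma~\ref{small}(2) and functional calculus, we may therefore assume that $g$ is a unit for some positive $g_0$ visible on $K$, and that $v^*vg=g$ for a contraction $v\in\overline{e_1B}$. Set
\[
Y=vT_1^*,\qquad k=\big(h_0(\tfrac14-Y^*Y)h_0\big)_+.
\]
Let $Q$ be the quotient of $B$ by the ideal generated by $k$.

We first work in $Q$, where $h_0Y^*Yh_0\ge h_0^2/4$. The element $W=Yh_0+(1-h_0^2)^{1/2}$ lies in $1+\her(h_0)$ and satisfies $W^*W\ge1/4$ and $e_2W=0$. Hence $q=1-W(W^*W)^{-1}W^*$ is a projection in $\her(h_0)$ with $qe_2=e_2$.

Put $z=qT_2g$. Choose an order zero map $\theta\colon M_2\to\her(zz^*)$ such that $r=\theta(e_{11})$ has norm one wherever $\|\pi(z)\|\ge1$. The element $l=(q-2r)_+$ is visible wherever $q$ is. This is clear if $\pi(r)=0$, and otherwise follows from $l\theta(e_{22})=\theta(e_{22})$. Choose a contraction $S_2\in\overline{lQg_0}$ of norm one on $K\cap\Prim(Q)$. If some $\pi$ in this set annihilated $(T_2-S_2)g$, then $\pi(z)=\pi(S_2)$ would have norm one. Then $\pi((2r-q)_+)$ would be a nonzero element of $\her(\pi(zz^*))$ annihilating $\pi(z)$, which is impossible. Lift $S_2$ to a contraction in $\overline{hBg}$.

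The set $K'$ of those $\pi\in K$ that annihilate $(T_2-S_2)g$ is closed in $K$, hence compact. We have just shown that $k$ is visible on $K'$. So is $h_0k$, and we choose a contraction $S_1\in\overline{h_0kBg}$ of norm one on $K'$.

Let $\pi\in K'$. Every $\xi$ in the closed range of $\pi(h_0k)$ satisfies $\|\pi(Y)\xi\|\le\|\xi\|/2$. If $\pi$ annihilated $(T_1-S_1)g$, then $\pi(S_1)=\pi(Y^*v)e$, where $e$ is the support projection of $\pi(g)$. Thus $\pi(S_1)^*$ would have norm at most $1/2$ on the range of $\pi(S_1)$, a contradiction.
\end{proof}

For $a,b\in B_+$ and $x\in B$, let $\nu(a,x,b)$ be the supremum of $\|uxw\|$ over contractions $u\in\her(a)$ and $w\in\her(b)$. For a positive contraction $a$, put $K(a)=\{\pi:\|\pi(a)\|=1\}$.

\begin{lma}\label{strict}
Let $a,b\in B_+$ and $x\in B$ be contractions. There are $a'\in\her(a)_+$ visible on $K(a)$ and $b'\in\her(b)_+$ visible on $K(b)$ with $\nu(a',x,b')<1$.
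\end{lma}

\begin{proof}
Index matrix units by $0,1,2$, and choose an order zero map $\theta\colon M_3\to\her(a)$ with $\theta(e_{00})$ of norm one on $K(a)$. For $j=1,2$, set
\[
t=\gamma_1(\theta(e_{00})),\quad h=\gamma_{1/2}(\theta(e_{00})),\quad w_j=\gamma_{1/4}(\theta)(e_{j0}),
\]
\[
z=xb,\quad X=hzz^*h,\quad g=(X-\tfrac16)_+,\quad T_j=w_j^*zz^*h\max(X,\tfrac16)^{-1}.
\]
Apply Lemma~\ref{avoid} with $K=\{\pi:\|\pi(X)\|\ge1/3\}$ to obtain $S_1,S_2\in\her(h)$. Put $L=(1+w_1S_1+w_2S_2)t\in\her(a)$. Since $hL=t$, this element is visible on $K(a)$. In any representation, each vector $\zeta$ in the closed range of $L$ satisfies
\begin{equation}\label{graph}
\|h\zeta\|^2\ge\tfrac13\|\zeta\|^2,\qquad w_j^*\zeta=S_jh\zeta.
\end{equation}
Choose $a'\in\her(LL^*)_+$ visible on $K(a)$, with a unit $p\in\her(LL^*)$.

We claim that $b(1-x^*p^2x)b$ is visible on $K(b)$. If $\pi\in K(b)$ annihilates it, then $\pi(px)$ is isometric on the range of $\pi(b)$. So $\pi(z)$ has norm one and range inside the closed range of $\pi(L)$. By \eqref{graph}, we get $\pi\in K$ and $\pi(T_jg)=\pi(S_jg)$ for $j=1,2$, a contradiction.

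By compactness, $k=(b(1-\delta-x^*p^2x)b)_+$ is visible on $K(b)$ for some $\delta>0$. Then $b'=bk^2b$ is visible there too, and $\nu(a',x,b')^2\le1-\delta$.
\end{proof}

\begin{prp}\label{orth}
Let $a,b\in B_+$ be visible on compact sets $K$ and $K'$, respectively. Given $x\in B$ and $\ep>0$, there are $a'\in\her(a)_+$ visible on $K$ and $b'\in\her(b)_+$ visible on $K'$ with $\nu(a',x,b')<\ep$.
\end{prp}

\begin{proof}
One bound $\lambda<1$ works in Lemma~\ref{strict} for all triples in $B$. Otherwise, choose triples $(a_n,b_n,x_n)$ for which $1-1/n$ does not work, apply the lemma in $\ell^\infty(B)$, and take coordinates.

Choose positive contractions $a_0,b_0$ with $K\subseteq K(a_0)$ and $K'\subseteq K(b_0)$, having units $a^+\in\her(a)$ and $b^+\in\her(b)$. Apply the lemma to $a_0$, $b_0$ and the normalization of $a^+xb^+$. This gives $\nu(a',x,b')\le\lambda\,\nu(a,x,b)$. Now iterate.
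\end{proof}

\section{Pureness of relative commutants}\label{sec3}

In this section, we prove Theorem~\ref{introB}. We first establish comparison and divisibility up to constants depending on nuclear dimension. The constants are then removed by the following result; see \cite[Proposition~4.9, Theorem~5.7]{APTV} and \cite[Proposition~4.3]{PTV}.

\begin{thm}[Antoine--Perera--Thiel--Vilalta]\label{reduction}
Let $E$ be an $n$-almost divisible $C^*$-algebra. If there is $m$ such that $x<_sy$ implies $x\le my$ in $\Cu(E)$, then $E$ is pure.
\end{thm}

Consider countable systems of equations and operator inequalities in norm-bounded unknowns from $B$. They may involve coefficients from $B^\dagger$, algebraic operations and continuous functional calculus. We call $B$ \emph{saturated} if such a system has a solution whenever each finite subsystem has arbitrarily good approximate solutions. The usual diagonal argument shows that $A_\U$ and $A_\infty$ are saturated.

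Until Theorem~\ref{commutant}, $B$ is pure and saturated, and $C\subseteq B$ is separable with nuclear dimension at most $d$. We set
\[
E=C'\cap B,\qquad m=2d+2.
\]
Since $M_n(E)=(C\otimes1_n)'\cap M_n(B)$, our statements about $E$ hold in $M_n(E)$ with the same constants. Cuntz inequalities in $E$ remain valid in $B$ after multiplying all elements by some $c\in C^\dagger_+$. For $a\in E_+$, the algebra $C^*(C,a)$ is an ideal in a quotient of $C^\dagger\otimes C([0,1])$, so its nuclear dimension is at most $2d+1$ \cite{WZ10}.

The next two lemmas adapt the factorization technique of Robert and Tikuisis \cite{RT17}. Let $\varphi_\alpha\colon M_{n_\alpha}\to C^\dagger$ have order zero, with supporting homomorphism $\rho_\alpha$. Put $p_\alpha=\varphi_\alpha(e_{11})$ and $B_\alpha=\overline{p_\alpha Bp_\alpha}$. There is a $*$-homomorphism
\[
\iota_\alpha\colon M_{n_\alpha}\otimes B_\alpha\to B,\qquad e_{jk}\otimes x\mapsto\rho_\alpha(e_{j1})x\rho_\alpha(e_{1k}).
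\]
For $b\in E$, we have $b\iota_\alpha(z\otimes x)=\iota_\alpha(z\otimes bx)$ and $\iota_\alpha(z\otimes p_\alpha b)=\varphi_\alpha(z)b$. Moreover, $\|\pi\iota_\alpha(z\otimes x)\|=\|z\|\|\pi(x)\|$ for every representation $\pi$.

\begin{lma}\label{cells}
Let $G\subseteq C^\dagger$ be a finite set of contractions containing $1$, and let $\eta>0$. There are a finite set $I=I_1\sqcup\dots\sqcup I_m$, completely positive contractions $\psi_\alpha\colon C^\dagger\to M_{n_\alpha}$ and order zero maps $\varphi_\alpha\colon M_{n_\alpha}\to C^\dagger$, for $\alpha\in I$, such that:
\begin{enumerate}[{\rm(1)}]
\item For each $i$, the maps $\varphi_\alpha$ with $\alpha\in I_i$ have orthogonal ranges.
\item $\|\sum_{\alpha\in I}\varphi_\alpha\psi_\alpha(c)-c\|<\eta$ for $c\in G$.
\item For each $i$ and all contractions $x_\alpha\in B_\alpha$, the elements $R(c)=\sum_{\alpha\in I_i}\iota_\alpha(\psi_\alpha(c)\otimes x_\alpha)$ satisfy $\|cR(1)-R(c)\|<\eta$ and $\|R(1)c-R(c)\|<\eta$ for $c\in G$.
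\end{enumerate}
\end{lma}

\begin{proof}
Take a sequence of $(d+1)$-colored approximations $\sum_l\varphi^{(l)}\psi^{(l)}$ of the identity of $C^\dagger$. In $(C^\dagger)_\infty$, each color defines a completely positive map $T$ dominated by the inclusion. Arveson's Radon--Nikodym theorem gives $T(c)=cT(1)=T(1)c$. We can therefore fix an approximation within $\eta$ on $G$ such that, with $h_l=\varphi^{(l)}\psi^{(l)}(1)$, both $ch_l$ and $h_lc$ are within $\eta/2$ of $\varphi^{(l)}\psi^{(l)}(c)$ for $c\in G$.

Fix $N>4/\eta$. Let $\lambda_1,\dots,\lambda_N$ be the hat functions on $[0,1]$ with peaks at $j/N$, so that $t=\sum(j/N)\lambda_j(t)$. Replace the pair of maps $(\varphi,\psi)$ belonging to each matrix block by the $N$ pairs $(\lambda_j(\varphi),\frac jN\psi)$. Sort these by $l$ and the parity of $j$. This gives (1) and (2).

For (3), let $l$ be the original color of $I_i$, and put $x=\sum_{\alpha\in I_i}\iota_\alpha(1\otimes x_\alpha)$. On the range of $\lambda_j(\varphi(1))$, the element $\varphi(1)$ is within $1/N$ of $j/N$. By orthogonality, both $\varphi^{(l)}\psi^{(l)}(c)x$ and $x\varphi^{(l)}\psi^{(l)}(c)$ are within $1/N$ of $R(c)$. Using this for $c$ and for $1$ proves (3).
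\end{proof}

\begin{lma}\label{colored}
Let $a\in E$ be a positive contraction.
\begin{enumerate}[{\rm(1)}]
\item Let $b_1,\dots,b_m\in E_+$ have units $b_i^+\in E$. If $ca\precsim cb_i$ in $B$ for all $c\in C^\dagger_+$ and all $i$, then $[a]\le\sum[b_i^+]$ in $\Cu(E)$.
\item If $x<_sy_i$ in $\Cu(E)$ for $i=1,\dots,m$, then $x\le\sum y_i$.
\item Let $a^+\in E$ be a unit for $a$, and let $k\ge1$. There are order zero maps $\theta_1,\dots,\theta_m\colon M_k\to E$ with $a^+\theta_i=\theta_i$ and $[a]\le(k+1)\sum[\theta_i(e_{11})]$ in $\Cu(E)$.
\end{enumerate}
\end{lma}

\begin{proof}
(1): Apply Lemma~\ref{cells} with $\eta\le1/4$. For $\alpha\in I_i$, choose $x_\alpha\in B_\alpha$ with $x_\alpha^*x_\alpha=(p_\alpha a-\eta)_+$ and $x_\alpha x_\alpha^*\in\her(p_\alpha b_i)$. Put
\[
X_i=\sum_{\alpha\in I_i}\iota_\alpha(\psi_\alpha(1)\otimes x_\alpha).
\]
Then $b_i^+X_i=X_i$, and $X_i$ commutes with $G$ up to $2\eta$. The sum $\sum X_i^*X_i$ is within $m\eta$ of $Ha$, where $H=\sum_\alpha\varphi_\alpha(\psi_\alpha(1)^2)$. With $k_i=\sum_{\alpha\in I_i}\varphi_\alpha\psi_\alpha(1)$, we have
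\[
H\ge\sum k_i^2\ge\frac1m\Big(\sum k_i\Big)^2\ge\frac1{2m}.
\]
Saturation now gives $X_i\in E$ with $b_i^+X_i=X_i$ and $\sum X_i^*X_i\ge a/2m$. This proves (1).

(2): Let $x'\ll x$. There are $a,b_i$ in a matrix algebra over $E$, and units $b_i^+$ for $b_i$, with $x'\le[a]<_s[b_i]$ and $[b_i^+]\le y_i$. For $c\in C^\dagger_+$, we get $[ca]<_s[cb_i]$ in $\Cu(B)$, and so $ca\precsim cb_i$. Apply (1).

(3): Lemma~\ref{relations} gives order zero maps $\sigma_\alpha\colon M_k\to\her(p_\alpha a)$ and $x_{\alpha,0},\dots,x_{\alpha,k}\in B_\alpha$ with $\sum_jx_{\alpha,j}^*x_{\alpha,j}=(p_\alpha a-\eta)_+$ and $\sigma_\alpha(e_{11})x_{\alpha,j}=x_{\alpha,j}$. Define $X_{i,j}$ as above, and set $\theta_i=\sum_{\alpha\in I_i}\iota_\alpha(\psi_\alpha(1)\otimes\sigma_\alpha(\cdot))$. These almost commute with $G$ and satisfy
\[
a^+\theta_i=\theta_i,\qquad X_{i,j}X_{i,j}^*\le\theta_i(e_{11}),\qquad\sum X_{i,j}^*X_{i,j}\ge a/2m-m\eta.
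\]
Saturation finishes the proof.
\end{proof}

The maps $\theta_i$ need not have orthogonal ranges, so (3) does not yet give divisibility. We first obtain orthogonality, at the cost of all control over Cuntz classes. Treating norm and rank separately in this way is also the strategy of \cite{OA2}.

\begin{lma}\label{visible}
Let $G\subseteq C$ be a finite set of contractions, and let $\ep,\eta>0$. There is $s\in B$ with $\|s\|\le m$ and $\|s^2\|<\eta$ such that, for $c\in G$ and $\pi\in\Prim(B)$,
\[
\|[s,c]\|<\eta,\qquad\text{and}\qquad\|\pi(c)\|\ge\ep\ \Longrightarrow\ \|\pi(sc)\|>\ep/4m.
\]
\end{lma}

\begin{proof}
By saturation, there is a unit $a\in B$ for $C$. Apply Lemma~\ref{cells} to $G\cup\{1\}$ with a small tolerance $\eta'<\ep/2$, and put $K_\alpha=\{\pi:\|\pi(p_\alpha a)\|\ge\ep/2m\}$. Choose $q_\alpha\in(B_\alpha)_+$ visible on $K_\alpha$, with a unit $q_\alpha^+\in B_\alpha$.

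For $\alpha\ne\beta$, apply Proposition~\ref{orth} successively to the finitely many elements $q_\alpha^+\rho_\alpha(e_{1j})\rho_\beta(e_{k1})q_\beta^+\in B$. Given $\eta''>0$, this shrinks the $q_\alpha$, keeping them visible on $K_\alpha$, until contractions from different algebras $\iota_\alpha(M_{n_\alpha}\otimes\her(q_\alpha))$ have products of norm at most $\eta''$. Choose square-zero contractions $s_\alpha\in\her(q_\alpha)$ of norm one on $K_\alpha$, and set
\[
s=\sum_{\alpha\in I}\iota_\alpha(\psi_\alpha(1)\otimes s_\alpha).
\]
Then $\|s\|\le m$, $\|s^2\|\le|I|^2\eta''$ and $\|[s,c]\|\le2m\eta'$.

Suppose that $\|\pi(c)\|\ge\ep$. Since $c=ca$, parts (1) and (2) of Lemma~\ref{cells} give $\alpha$ with $\|\psi_\alpha(c)\|\|\pi(p_\alpha a)\|\ge\ep/2m$. Hence $\pi\in K_\alpha$. Writing $y_\beta=\iota_\beta(\psi_\beta(c)\otimes s_\beta)$, we get $\|\pi(y_\alpha)\|\ge\ep/2m$. The element $sc$ is within $m\eta'$ of $\sum y_\beta$. Multiplying this sum by $y_\alpha^*$ shows that
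\[
\|\pi(sc)\|\ge\ep/2m-2m|I|\eta''/\ep-m\eta'.
\]
It suffices to choose first $\eta'$ and then $\eta''$ small enough.
\end{proof}

The next lemma restores a uniform bound.

\begin{lma}\label{halving}
Put $M=2m(2m+1)$. There is a positive contraction $f\in E$ such that, for every $c\in C_+$,
\[
[c]\le M[c(f-\tfrac23)_+]\quad\text{and}\quad[c]\le M[c(\tfrac13-f)_+]\qquad\text{in }\Cu(B).
\]
\end{lma}

\begin{proof}
Choose a unit $a\in B$ for $C$ and a unit $a^+\in B$ for $a$; both lie in $E$. Apply Lemma~\ref{colored}(3) with $k=2m$. Let $u$ be a scalar multiple of $\sum\theta_i(e_{11})$, so large that $u_0=(u-1)_+$ satisfies $[(a-\frac12)_+]\le\frac M2[u_0]$ in $\Cu(E)$. Then
\begin{equation}\label{ranks}
[c]\le\tfrac M2[cu_0],\qquad 2m[cu]\le m[c]\qquad(c\in C_+).
\end{equation}
Set $w=(\frac14-u)_+$ and $w^+=1-\gamma_{1/2}(u)$.

\smallskip
\textbf{Claim:} \emph{Let $T\subseteq C_+$ be a finite set of contractions, and let $\ep>0$. There are a positive contraction $f\in E$ and $f',f''\in E^\dagger_+$ with $ff'=f'$ and $ff''=0$, such that $[(c-3\ep)_+]$ is below both $M[cf']$ and $M[cf'']$ for $c\in T$.}
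\smallskip

Apply Lemma~\ref{visible} to $C^*(C,u)$, with finite sets $G\supseteq T$. We obtain uniformly bounded elements $s$ that are square-zero and commute with $C^*(C,u)$ to any prescribed accuracy. There is $\kappa>0$, independent of this accuracy, such that $v=(cs^*sc-2\kappa)_+$ is visible wherever $\|\pi(c)\|\ge\ep$, for $c\in T$.

Fix such $s$ and $c$, and put $c'=(c-2\ep)_+$ and $x=[c']$. The ideal generated by $v$ contains $(c-\ep)_+$, so $x\le L[v]$ for some $L$. Also $x\le[c'w]+[c'u]$, so \eqref{ranks} gives $2mx\le2m[c'w]+mx$. By induction on $n$, and then for $n\ge L$,
\[
(n+1)mx\le2nm[c'w]+mx\le nm\big(2[c'w]+[v]\big).
\]
Almost unperforation yields $x\le2[c'w]+[v]$, in which $L$ no longer appears. Hence
\[
(c-3\ep)_+\lhd\gamma_\ep(c)w^+\oplus\gamma_\ep(c)w^+\oplus\gamma_{2\kappa}(cs^*sc).
\]
By saturation, these relations hold for some $s$ that commutes with $C^*(C,u)$ and has $s^2=0$. For this $s$, set
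\[
f=\gamma_1(u)(1-\gamma_\kappa(s^*s)),\quad f'=u_0(\tfrac\kappa2-s^*s)_+,\quad f''=w^++(s^*s-\kappa)_+.
\]
Then $ff'=f'$, $ff''=0$ and $[(c-3\ep)_+]\le3[cf'']$. Since $ss^*$ is orthogonal to $s^*s$, we also have
\[
[cu_0]\le[cf']+[cu_0s^*s]=[cf']+[cu_0ss^*]\le2[cf'].
\]
Together with \eqref{ranks}, this proves the claim.

Let $c$ range over a countable dense set of positive contractions in $C$, and $q$ over the positive rationals. Consider a positive contraction $f\in E$ and columns $X=X_{c,q}$, $Y=Y_{c,q}$ of length $M$, subject to
\[
X^*X=Y^*Y=(c-3q)_+,\quad fX=\gamma_q(c)X=X,\quad fY=0,\quad\gamma_q(c)Y=Y.
\]
The claim, applied to the elements $(c-q)_+$, solves every finite subsystem. So the whole system has a solution. Given a positive contraction $c_0\in C$ and $q$, choose $c$ with $\|c-c_0\|<q/2$. Then $(c_0-4q)_+\precsim(c-3q)_+$ and $\gamma_q(c)\precsim c_0$ in $C$. Letting $q\to0$ gives both inequalities for $c_0$.
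\end{proof}

\begin{thm}\label{commutant}
Let $B$ be pure and saturated, and let $C\subseteq B$ be separable with locally finite nuclear dimension. Then $C'\cap B$ is pure.
\end{thm}

\begin{proof}
First assume that $C$ has nuclear dimension at most $d$. Given a positive contraction $a\in E$, apply Lemma~\ref{halving} to $C^*(C,a)$. The resulting constant $M$ depends only on $d$. The inequalities of that lemma hold for $c(a-\ep)_+$ whenever $c\in C^\dagger_+$ and $\ep>0$. Applying Lemma~\ref{colored}(1) and letting $\ep\to0$, we get
\[
[a]\le mM[a(f-\tfrac12)_+],\qquad[a]\le mM[a(\tfrac12-f)_+]\qquad\text{in }\Cu(E).
\]
The two elements on the right are orthogonal and lie in $\her(a)$. Put $N=(mM)^m$. By repeated splitting, for every positive matrix $a$ over $E$ there are $y_1,\dots,y_m\in\Cu(E)$ with $\sum y_i\le[a]$ and $[a]\le Ny_i$ for each $i$.

Now let $x'\ll x$ in $\Cu(E)$ and $k\ge1$. Choose a positive contraction $a$ with a unit $a^+$ such that $x'\le[a]$ and $[a^+]\le x$, and choose $y_i$ as above for $a^+$. Apply Lemma~\ref{colored}(3) with $k'=kmN+1$, and put $z=\sum[\theta_i(e_{11})]$. Then
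\[
k'(kz)\le km[a^+]\le(k'-1)y_i\qquad(i=1,\dots,m).
\]
By Lemma~\ref{colored}(2), $kz\le\sum y_i\le x$. Moreover, $x'\le(k'+1)z\le mN(k+1)z$. Thus $E$ is $(mN-1)$-almost divisible. By Lemma~\ref{colored}(2) and Theorem~\ref{reduction}, it is pure.

In general, every finite subset of $C$ is approximately contained in a subalgebra $C_0\subseteq C$ of finite nuclear dimension. The algebra $C_0'\cap B$ is pure and contains $C'\cap B$. So the relations of Lemma~\ref{relations}, for data from $C'\cap B$, have solutions that almost commute with any given finite subset of $C$. By saturation, they have solutions in $C'\cap B$.
\end{proof}

\begin{cor}\label{char}
Conditions {\rm(1)}, {\rm(2)} and {\rm(3)} of Theorem~\ref{introB} are equivalent.
\end{cor}

\begin{proof}
(1)$\Rightarrow$(2): Combine Lemma~\ref{relations} and Theorem~\ref{commutant}.

(2)$\Rightarrow$(3): Quotients of pure algebras are pure.

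(3)$\Rightarrow$(1): Given finitely many elements of $A$, choose a unit $h\in A_\U$ for them, and let $C=C^*(h)$. They lie in $D=\{x\in A_\U:hx=x=xh\}$, which embeds as a hereditary subalgebra of the quotient in (3). So $D$ is pure, and the relations of Lemma~\ref{relations} for data from $A$ can be solved in $A_\U$. Cuntz inequalities between elements of $A$ descend from $A_\U$ to $A$. Order zero maps from $M_k$ into $\her(a)_\U$ lift to sequences of order zero maps into $\her(a)$. Hence $A$ is pure.
\end{proof}

\section{Embeddings of the Jiang--Su algebra}\label{sec4}

In this section, we deduce existence and uniqueness of unital embeddings of $\Z$.

By \cite{JS99}, $\Z$ is the closure of an increasing union of prime dimension-drop algebras $Z_l$, and it has approximately inner half-flip. Thus, for finite $F\subseteq\bigcup Z_l$ and $\ep>0$, there are $l$ with $F\subseteq Z_l$ and a unitary $u\in Z_l\otimes Z_l$ such that $\|u(1\otimes z)u^*-z\otimes1\|<\ep$ for $z\in F$. Consequently:
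\begin{equation}\label{flip}
\parbox{0.85\textwidth}{Any two unital $*$-homomorphisms from $Z_l$ with commuting ranges agree within $\ep$ on $F$ after a unitary conjugation.}
\end{equation}

Each prime dimension-drop algebra $Z_{p,q}$ maps unitally to $Z_{N,N+1}$ for $N\ge pq$. Indeed, it has unital representations of dimensions $N$ and $N+1$, and any two of its unital representations on the same finite-dimensional space are homotopic. Every unital, pure algebra receives unital maps from all $Z_{N,N+1}$ (\cite[Proposition~4.9]{NR16}, \cite[Corollary~3.3]{PTV}), and hence from all $Z_l$.

\begin{thm}\label{exist}
Every unital, pure $C^*$-algebra $A$ admits a unital $*$-homomorphism $\Z\to A$.
\end{thm}

\begin{proof}
After passing to a subsequence, we have increasing finite sets $F_l\subseteq Z_l$, whose union meets each $Z_j$ densely, such that \eqref{flip} holds for $Z_l$, $F_l$ and $2^{-l}$. Start with any unital $\varphi_1\colon Z_1\to A$.

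Given $\varphi_l\colon Z_l\to A$, the algebra $\varphi_l(Z_l)'\cap A_\U$ is pure by Theorem~\ref{commutant}, so it receives a unital map from $Z_{l+1}$. By \eqref{flip}, a unitary conjugate of this map agrees with $\varphi_l$ within $2^{-l}$ on $F_l$. Since $Z_{l+1}$ is semiprojective \cite{ELP98}, there is a unital $\varphi_{l+1}\colon Z_{l+1}\to A$ with the same property. The maps $\varphi_l$ converge pointwise on each $Z_j$, and the limit extends to $\Z$.
\end{proof}

For uniqueness, we must implement Cuntz subequivalences by unitaries without assuming stable rank one. Factoring through nilpotents for this purpose goes back to Robert's work on $\Z$-stable algebras \cite{Rob16}.

\begin{lma}\label{unitary}
Let $B$ be unital and pure, and let $M\ge1$. There is $L=L(M)$ with the following property. Let $D\subseteq B$ be hereditary, and let $x=\sum_{j=1}^nx_j$ with $x_j\in D$ and $x_j^*x_k=0=x_jx_k^*$ for $j\ne k$. Suppose that $r,r'\in D_+$ satisfy
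\[
xr=0=r'x,\qquad[1]\le M[r],\qquad[1]\le M[r'],
\]
and that $L[x_j^*x_j]\le[1]$ for all $j$. Let $x=v|x|$ be the polar decomposition. Then, for every $\ep>0$, some unitary $u\in1+D$ agrees with $v$ on $\chi_{(\ep,\infty)}(|x|)$.
\end{lma}

\begin{proof}
There is $M'$ such that, whenever $[1]\le M[r]$ and $[1]\le M[r']$, one can find positive $s,s'$ with units $t\in\her(r)$ and $t'\in\her(r')$ satisfying
\[
\|tt'\|<1,\qquad[1]\le M'[s],\qquad[1]\le M'[s'].
\]
Otherwise, take pairs $(r_j,r_j')$ for which $M'=j$ fails. By functional calculus, we may assume that $1\lhd r_j\otimes1_M$ and $1\lhd r_j'\otimes1_M$. Apply Lemma~\ref{strict} in $\ell^\infty(B)$ to $(r_j)$, $(r_j')$ and $1$. The resulting elements are full, and so are suitable cut-downs. Taking coordinates gives a contradiction. Set $L=M'+1$.

Assume first that $n=1$. Almost unperforation gives $x^*x\precsim s$ and $x^*x\precsim s'$. For $\delta>0$, choose $\omega\in\overline{sB}$ and $\omega'\in\overline{s'B}$ with $\omega^*\omega=\omega'^*\omega'=\gamma_\delta(|x|)$. Then $y=v(|x|-\delta)_+$ factors in $D$ as
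\[
y=(y\omega'^*)(\omega'\omega^*)\omega.
\]
The outer factors have square zero. So does $(1-tt')\omega'\omega^*=(1-t)\omega'\omega^*$, and $1-tt'$ is invertible. Hence all three factors, and therefore $x$, lie in the closure of the invertibles of $D^\dagger$. By \cite[Theorem~5]{Ped87}, some unitary in $D^\dagger$ agrees with $v$ on $\chi_{(\ep,\infty)}(|x|)$. If its scalar part is $e^{i\vartheta}$, multiply it on the right by $\exp(i\vartheta(\gamma_\ep(|x|)-1))$.

In general, put $P_j=\chi_{(\ep,\infty)}(|x_j|)$. Suppose that $u\in1+D$ is a unitary with $uP_i=vP_i$ for $i<j$. Let $D'$ be the two-sided annihilator in $D$ of the projections $vP_iv^*=uP_iu^*$, $i<j$. It contains $x_ju^*$, $uru^*$ and $r'$. The first case, applied to these elements, gives a unitary $w\in1+D'$ such that $wuP_i=vP_i$ for $i\le j$. Induction finishes the proof.
\end{proof}

An \emph{$N$-pair} $(\Phi,v)$ in a unital algebra consists of an order zero map $\Phi$ from $M_N$ and an element $v$ with
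\[
v^*v=1-\Phi(1),\qquad\Phi(e_{11})v=v.
\]
The universal unital algebra generated by an $N$-pair is $Z_{N,N+1}$ \cite[Proposition~2.1]{Sat10}; see also \cite[Proposition~5.1]{RW10}.

We need particular $N$-pairs in $\Z$. Here \emph{rank} refers to the dimension function of the unique trace, for which $\Z$ has strict comparison. By \cite[Theorem~2.1]{Ror04}, there is an order zero map $\Theta\colon M_N\to\Z$ such that $\Theta(1)$ has Lebesgue distribution on $[0,1]$. Let $0<\delta<1/9N$ and $L\ge1$. Choose continuous $f^-,f,f^+\colon[0,1]\to[0,1]$, each a unit for the preceding one, such that:
\begin{itemize}
\item $\{f^-\ne0\}$ has measure greater than $1-2\delta$;
\item $\{f^+\ne0\}$ is a finite disjoint union of open subintervals of $(\delta,1)$, each shorter than $1/L$.
\end{itemize}
Put $\Phi=f(\Theta)$ and $\Phi^\pm=f^\pm(\Theta)$. Some positive $r$ of rank $\delta$ is orthogonal to $\Phi^+$. There are orthogonal $b_0,b\in\her(\Phi^-(e_{11}))_+$ of rank greater than $1/3N$. Since $1-\Phi(1)$ has a unit of rank less than $3\delta$, there is $v\in\overline{b_0\Z}$ with $v^*v=1-\Phi(1)$. Then $(\Phi,v)$ is an $N$-pair, $bv=0$, and $[1]\le3N[b]$. We call these data a \emph{$(\delta,L)$-model}.

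\begin{thm}\label{unique}
Let $A$ be unital and pure. Any two unital $*$-homomorphisms $\varphi,\psi\colon\Z\to A$ are approximately unitarily equivalent.
\end{thm}

\begin{proof}
We work in $B=A_\U$. By Theorems~\ref{commutant} and~\ref{exist}, each separable subalgebra of $B$ of finite nuclear dimension commutes with a unital copy of $\Z$.

Fix $F$, $\ep$ and $l$ as in \eqref{flip}, and choose $N$ such that $Z_l$ maps unitally to $Z_{N,N+1}$. If two unital maps $\Z\to B$ commute with a common $N$-pair, then they agree within $2\ep$ on $F$ after a unitary conjugation.

Choose $\delta<1/(9N\,L(3N))$ and an integer $M>2/\delta$. In a copy of $\Z$ commuting with $\varphi$, take a $(\delta,L(M))$-model. In a copy commuting with $\psi$, take a $(\delta/2,1)$-model, whose data we denote with primes. Let $\rho,\rho'$ be the supporting homomorphisms of $\Theta,\Theta'$.

\smallskip
\emph{Step 1: Nesting the order zero maps.}
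The rank of $\Phi^+(e_{11})$ is strictly smaller than that of $\Phi'^-(e_{11})$. Comparing multiples of both with multiples of $[1]$, and using almost unperforation, gives $\Phi^+(e_{11})\precsim\Phi'^-(e_{11})$ in $B$. Choose $y$ with $y^*y=(\Phi^+(e_{11})-\frac12)_+$ and $yy^*\in\her(\Phi'^-(e_{11}))$. Put
\[
x=\sum_i\rho'(e_{i1})y\rho(e_{1i})\in B.
\]
Then $x$ intertwines $\rho$ and $\rho'$, and $x^*x=(\Phi^+(1)-\frac12)_+$. We have $xr=0=r'x$. The intervals of $\{f^+\ne0\}$ split $x$ into orthogonal summands of rank less than $1/L(M)$. By Lemma~\ref{unitary}, a unitary agrees with the polar part of $x$ on the support of $\Phi(1)$. After conjugating $\varphi$ and its model by this unitary, $P=\Phi(1)$ and $P'=\Phi'(1)$ satisfy
\[
\Phi=P\rho'(\cdot)=\rho'(\cdot)P,\qquad P'P=P.
\]

\emph{Step 2: An intermediate copy of $\Z$.}
The map $\Psi=(\Phi+\Phi')/2$ has order zero. With $H=\Psi(1)$, we have $P=(2H-1)_+$ and $P'=\min(2H,1)$. It follows that $\Psi$ and $v\max(1-H,\frac12)^{1/2}$ form an $N$-pair. The algebra they generate is a quotient of $Z_{N,N+1}$, so it commutes with some unital $\zeta\colon\Z\to B$. This algebra contains the two $N$-pairs
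\[
(\Phi,v)\qquad\text{and}\qquad(\Phi',v''),\quad\text{where }v''=v(1-P')^{1/2}.
\]

\emph{Step 3: Conjugating $(\Phi',v'')$ to $(\Phi',v')$.}
Let $D$ be the hereditary subalgebra of elements for which $\Phi'(e_{11})$ is a unit. It contains $b$, $b'$ and $x'=v'v''^*$, and $x'b=0=b'x'$. Moreover, $x'^*x'\precsim1-P'$, which has rank less than $\delta$. So Lemma~\ref{unitary} applies with constant $3N$. Since $|v'|=|v''|$, it gives unitaries $w\in1+D$ with $wv''$ arbitrarily close to $v'$. The unitary
\[
W=1+\sum_i\Phi'(e_{i1})(w-1)\Phi'(e_{1i})
\]
commutes with $\Phi'$ and acts trivially on $1-P'$, so $Wv''W^*=wv''$. By saturation, there is a unitary $W$ commuting with $\Phi'$ such that $Wv''W^*=v'$.

\smallskip
Now $\varphi$ and $\zeta$ commute with $(\Phi,v)$, while $W\zeta(\cdot)W^*$ and $\psi$ commute with $(\Phi',v')$. Hence $\varphi$ and $\psi$ agree within $4\ep$ on $F$ after conjugation by a unitary of $A_\U$. Lifting this unitary completes the proof.
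\end{proof}

\begin{thm}\label{factor}
Let $A$ be unital and pure, let $C$ be separable with locally finite nuclear dimension, and let $\varphi\colon C\to A$ be a $*$-homomorphism. There is a $*$-homomorphism $\psi\colon C\otimes\Z\to A$ such that $\psi(\cdot\otimes1)$ is approximately unitarily equivalent to $\varphi$.
\end{thm}

\begin{proof}
The algebra $E=\varphi(C)'\cap A_\infty$ is unital and pure by Theorem~\ref{commutant}. Choose a unital $\zeta\colon\Z\to E$, and consider $\varphi\times\zeta\colon C\otimes\Z\to A_\infty$. Each map $\eta\colon\mathbb N\to\mathbb N$ tending to infinity induces an endomorphism $\eta^*$ of $A_\infty$ that fixes $A$ and hence maps $E$ into itself. By Theorem~\ref{unique}, $\eta^*\zeta$ and $\zeta$ are approximately unitarily equivalent in $E$.

Thus $\varphi\times\zeta$ is approximately unitarily equivalent to all of its reparametrizations. By \cite[Theorem~4.3]{Gab20}, a map with this property is approximately unitarily equivalent to one taking values in $A$.
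\end{proof}

Theorem~\ref{introB} fails for exact subalgebras, as $C=A=C_r^*(\mathbb F_2)$ shows. Our proof needs a bound on the number of colors in Lemma~\ref{cells}, which leaves the following open.

\begin{qst}\label{question}
If $A$ is pure, is $C'\cap A_\U$ pure for every separable, nuclear $C\subseteq A_\U$?
\end{qst}

\end{document}
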